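\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{introthm}{Theorem}
\newtheorem{introqst}[introthm]{Question}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}

\title{Simple amenable groups whose $d$-generated subgroups are finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 1$, we construct an infinite, simple, amenable group which is generated by $d+1$ elements and in which any $d$ elements generate a finite subgroup. In particular, a simple binary finite group need not be locally finite, and every integer $n\geq 2$ is the minimal number of generators of an infinite simple amenable group.
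\end{abstract}

\maketitle

\section{Introduction}

In 1964, Golod solved the general Burnside problem by constructing infinite, finitely generated torsion groups \cite{Golod64}. His method gives much more: for every $d$, there is an infinite $(d+1)$-generated $p$-group all of whose $d$-generated subgroups are finite (see \cite{Golod68}). Thus a \emph{binary finite} group, that is, a group in which any two elements generate a finite subgroup, need not be locally finite.

Golod's groups are residually finite. Infinite, finitely generated, simple torsion groups were found later by quite different means, and it is natural to ask whether the two phenomena can occur together.

\begin{introqst}[{cf.\ Shunkov, \cite[Problems 4.74(b) and 6.60]{Kourovka}}]\label{qst}
Is there a simple binary finite group which is not locally finite? Can such a group be finitely generated?
\end{introqst}

Shunkov's problems\footnote{The wording of Question~\ref{qst} is ours, and the numbers of Shunkov's problems are quoted from memory.} concern two variants, one for $2$-groups and one for the larger class of periodic biprimitively finite groups. Local finiteness has to be excluded because of examples such as the finitary alternating group. Note also that one cannot simply pass to a simple quotient of one of Golod's groups, as that quotient may well be finite.

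In this paper, we answer both parts of Question~\ref{qst} positively, and we do so within the class of amenable groups. We obtain:
\begin{enumerate}
\item infinite, finitely generated, simple groups whose $d$-generated subgroups are finite, for every $d$ and with the optimal number of generators (Theorem~\ref{thm:main});
\item finitely generated simple amenable groups which are not $2$-generated, and indeed such groups of every rank $n\geq 2$ (Corollary~\ref{cor:main}).
\end{enumerate}
Here the \emph{rank} of a group is the least size of a generating set. Before stating the results in full, we review what is known.

\subsection{Generators of infinite simple groups}

Every finite simple group is $2$-generated, and Wiegold asked whether this persists for finitely generated infinite simple groups \cite[Problem 6.44]{Kourovka}. Guba showed that it does not, by constructing a finitely generated simple group whose $2$-generated subgroups are free \cite{Guba}. Osin and Thom proved that every $n\geq2$ is the rank of an infinite simple group \cite[Corollary 1.2]{OT}. Their lower bound comes from the first $\ell^2$-Betti number, which vanishes for amenable groups \cite{CG}. Hence neither construction produces amenable examples. See \cite{Harper} for a survey.

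The first infinite, finitely generated, simple amenable groups are the derived topological full groups of minimal subshifts, by work of Matui \cite{Matui} and Juschenko--Monod \cite{JM}. Nekrashevych then found simple torsion groups of intermediate growth \cite{Nek18}. Recent additions include simple amenable torsion groups of exponential growth \cite{Zhang} and the announcement of a finitely presented example \cite{OpenAI}. We know of no earlier simple amenable group that was shown to need three generators. For the large class of simple vigorous groups of homeomorphisms of the Cantor space, finite generation is known to imply $2$-generation \cite{BEH,BDHH}.

On the side of torsion groups, the simple Tarski monsters of Olshanskii \cite{Ol} are $2$-generated, and so are not binary finite. Ershov and Jaikin-Zapirain strengthened Golod's theorem considerably \cite{EJ}, but their groups are again residually finite. Golod--Shafarevich groups are moreover never amenable \cite{Ershov}.

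\subsection{Simple groups with finite $d$-generated subgroups}

Our main result is the following.

\begin{introthm}\label{thm:main}
For every integer $d\geq1$, there is an infinite group $\Gamma$ such that
\begin{enumerate}[label=(\roman*)]
\item $\Gamma$ is generated by $d+1$ elements;
\item every subgroup of $\Gamma$ generated by $d$ elements is finite;
\item $\Gamma$ is simple;
\item $\Gamma$ is amenable;
\item every finite group embeds into $\Gamma$.
\end{enumerate}
For each $d$, there are $2^{\aleph_0}$ pairwise non-isomorphic such groups.
\end{introthm}

The case $d=1$ of (ii)--(iv) is due to Nekrashevych \cite{Nek18}. For $d\geq2$, we know of no earlier infinite, finitely generated group satisfying (ii) and (iii), even without amenability.

Recall that a group $G$ is \emph{biprimitively finite} if, for every finite subgroup $Q$, any two elements of prime order in $N_G(Q)/Q$ generate a finite group.

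\begin{introcor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item There is an infinite, $3$-generated, simple binary finite group. It is periodic and biprimitively finite, it contains elements of every finite order, and it is not locally finite.
\item For every $n\geq2$, there is an infinite simple amenable torsion group of rank exactly $n$.
\end{enumerate}
\end{introcor}

Because of (v), our groups say nothing about the versions of Question~\ref{qst} for $p$-groups or for groups without involutions.

\subsection{Small corners and area}

The construction resembles one in the work of Bouwen, Castillejos and Curda on the generator problem for $C^*$-algebras \cite[Section 3]{BCC}, which in turn builds on Shen's work on $\mathrm{II}_1$ factors \cite{Shen}. They produce a sequence of matrix algebras in which the data needed to generate each term is stored in a small corner of the preceding one. The corners are mutually orthogonal, so that infinitely many pieces of data fit into finitely many elements. The room that an element takes up is measured by its \emph{area}, the proportion of its matrix entries which are non-zero.

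Our analogues of the matrix algebras are alternating groups $\Alt(\Omega_1)\leq\Alt(\Omega_2)\leq\cdots$. The permutation that leads from one of them to the next is stored in a small corner of $d$ fixed involutions. The union of the alternating groups then forces simplicity.

We use a dimension count as well. On a finite set $\Omega$, our involutions offer almost $d|\Omega|$ positions in which to store the next permutation. A given $d$-tuple of group elements has $d|\Omega|$ non-zero matrix entries, and each imposes one linear condition over $\F_2$ on the set of positions used. Essentially only $(d-1)|\Omega|$ of these conditions matter. We can therefore store the permutation in such a way that the given tuple cannot read it, and this makes the subgroup generated by the tuple finite. No result of \cite{BCC} or \cite{Shen} is needed in the proofs.

Several other ingredients have precedents. Assembling orbits from long chains of finite tiles is in the spirit of \cite{Nek18,Nek19}. Merging generators with disjoint supports and coprime orders is a standard device, used for full groups by Le Ma\^itre \cite{LM}. Finding mod $p$ cocycles with restricted support by a dimension count is a technique of Lackenby \cite{Lackenby}. Obtaining amenability from sufficiently fast approximation by amenable groups is familiar from \cite{Erschler,OOS}, among others.

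\subsection*{AI statement} The arguments and the text of this paper were produced by an AI system.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$. Groups act on the left, and $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Permutation groups}

We will use the following elementary facts.
\begin{enumerate}[label=(A\arabic*)]
\item For odd $n\geq3$, the cycles $(1\,2\,\cdots\,n)$ and $(1\,2\,3)$ generate $\Alt(n)$.
\item If $\alpha,\alpha'$ are distinct points of a finite set $A$, then the $3$-cycles $(z\;\alpha\;\alpha')$ with $z\in A\setminus\{\alpha,\alpha'\}$ generate $\Alt(A)$.
\item If the supports of two permutations $g,h$ have exactly one point $x$ in common, then $[g,h]=(x\;gx\;hx)$.
\end{enumerate}

\begin{lemma}\label{lem:bounded}
A finitely generated group of permutations whose orbits have uniformly bounded size is finite.
\end{lemma}

\begin{proof}
Let $n$ bound the size of the orbits. The homomorphisms from the group to $\Sym(n)$ separate its elements, and there are only finitely many of them.
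\end{proof}

\subsection{Amenability}

A group $\Gamma$ generated by a finite set $S$ is amenable if and only if, for every $\varepsilon>0$, there is a probability measure $\eta$ on $\Gamma$ with $\|s\eta-\eta\|_1\leq\varepsilon$ for all $s\in S$. This is Reiter's condition, and it is equivalent to the existence of F\o lner sets (see \cite{Paterson}). The next lemma is a finitary form of the fact that (locally finite)-by-amenable groups are amenable.

\begin{lemma}\label{lem:reiter}
Let $F$ be a group generated by a finite set $S$, let $\lambda$ be a homomorphism from $F$ onto an amenable group, and let $\varepsilon>0$. There is a finite set $E\subseteq\ker\lambda$ with the following property. If $\pi\colon F\to\Gamma$ is a homomorphism such that $\pi(E)$ generates a finite group, then there is a probability measure $\eta$ on $\Gamma$ with $\|\pi(s)\eta-\eta\|_1\leq\varepsilon$ for all $s\in S$.
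\end{lemma}

\begin{proof}
Lift a F\o lner set of $\lambda(F)$ to a finite set $A\subseteq F$ on which $\lambda$ is injective. We may arrange that, for each $s\in S$ and all but at most $\varepsilon|A|/2$ elements $g\in A$, there is $g'\in A$ with $\lambda(sg)=\lambda(g')$. Let $E$ consist of all the resulting elements $(g')^{-1}sg$.

Given $\pi$ as in the statement, let $\omega$ be the uniform measure on $\langle\pi(E)\rangle$ and put $\eta=|A|^{-1}\sum_{g\in A}\pi(g)\omega$. Whenever $g'$ is defined, we have $\pi(s)\pi(g)\omega=\pi(g')\omega$. For fixed $s$, the map $g\mapsto g'$ is injective, and the estimate follows.
\end{proof}

\section{Groups with a tower of alternating subgroups}\label{sec:groups}

Fix $d\geq1$ for the rest of the paper. In this section, we define a family of groups of homeomorphisms of the Cantor space and show that all of them are simple and $(d+1)$-generated. We also give a criterion for a subgroup to be finite. The parameters will be chosen in \S\ref{sec:choice}.

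\subsection{Gluing data}

\begin{notation}
Given positive integers $(k_j)_{j\geq0}$ and $(D_j)_{j\geq1}$, we write
\[
I_0=\{5,\dots,k_0\},\qquad I_j=\{D_j+1,\dots,k_j-D_j\}\quad(j\geq1),
\]
and
\[
\Omega_j=[k_0]\times\dots\times[k_j],\qquad P_j=I_0\times\dots\times I_j,\qquad X=\prod_{j\geq0}[k_j].
\]
The coordinates of $x\in X$ are $x_0,x_1,\dots$, and $x|_j=(x_0,\dots,x_j)\in\Omega_j$. We let $\Sym(\Omega_j)$ act on the coordinates $0,\dots,j$. This gives inclusions $\Sym(\Omega_j)\leq\Sym(\Omega_{j+1})\leq\Homeo(X)$, under which $\Alt(\Omega_j)\leq\Alt(\Omega_{j+1})$.
\end{notation}

\begin{defn}\label{def:data}
\emph{Gluing data} consist of integers $(k_j)_{j\geq0}$, $(D_j)_{j\geq1}$ and sets $(c_j)_{j\geq1}$ such that
\begin{enumerate}[label=(P\arabic*)]
\item $k_0$ and $k_1$ are odd, and $k_0\geq20(d+1)$;
\item $D_j\geq2j+2$ and $k_j\geq2^{j+2}(d+1)D_j$ for all $j\geq1$;
\item $c_j$ is a non-empty subset of $P_{j-1}\times[d]$;
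\item for all $j\geq1$, $i\in[d]$ and $(x_1,\dots,x_{j-1})$, the number of $x_0\in[k_0]$ with $((x_0,\dots,x_{j-1}),i)\in c_j$ is even.
\end{enumerate}
\end{defn}

By (P1) and (P2), the set $P_j$ fills most of $\Omega_j$:
\begin{equation}\label{eq:density}
\frac{|\Omega_j\setminus P_j|}{|\Omega_j|}\leq\frac4{k_0}+\sum_{h=1}^j\frac{2D_h}{k_h}\leq\frac{7}{10(d+1)}.
\end{equation}

For $j\geq1$ and $1\leq n<k_{j+1}$, the \emph{$n$-th junction of stage $j$} is the set of $x\in X$ such that
\[
(x_j,x_{j+1})\in\{(k_j,n),\ (1,n+1)\}.
\]
The junctions of a given stage are pairwise disjoint. To \emph{cross} a junction means to replace one of these two pairs by the other, leaving the remaining coordinates unchanged.

For $i\in[d]$, define $b_{j,i}\in\Sym(\Omega_{j+1})$ as follows. If $x$ lies in a junction of stage $j$ and $(x|_{j-1},i)\in c_j$, then $b_{j,i}$ makes $x$ cross that junction. All other points are fixed. Then $b_{j,i}^2=1$.

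A point moved by $b_{j,i}$ has $x_j\in\{1,k_j\}$, whereas a point moved by $b_{h,i}$ with $h>j$ has $x_j\in I_j$. The supports of $b_{1,i},b_{2,i},\dots$ are therefore pairwise disjoint, and we may define
\begin{equation}
a_i=\prod_{j\geq1}b_{j,i}.
\end{equation}
Since $b_{j,i}$ does not change the coordinates below $j$, the partial products converge uniformly. Hence $a_i$ is a homeomorphism with $a_i^2=1$. It fixes every point with $x_0\leq4$.

Finally, let $m\in\Alt(\Omega_1)$ be the $3$-cycle on the points $(1,1),(2,1),(3,1)$, and let $t$ be a cycle of length $|\Omega_1|$ in which these points are consecutive. By (P1) and (A1), $\langle t,m\rangle=\Alt(\Omega_1)$.

\begin{defn}
The group associated to the gluing data is
\[
\Gamma=\langle t,m,a_1,\dots,a_d\rangle\leq\Homeo(X).
\]
\end{defn}

One may picture $\Omega_{j+1}$ as a row of $k_{j+1}$ copies of $\Omega_j$. Each of these is itself a row of copies of $\Omega_{j-1}$, and only its first and last copy are used to attach it to its neighbours. These are the small corners mentioned in the introduction. The set $c_j$ records at which points, and by which involutions, the attachment is made. Later attachments are made inside $P_j$, far from these corners.

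\subsection{Obtaining simplicity}

We first recover all the alternating groups from the generators.

\begin{lemma}\label{lem:alt}
For every $j\geq1$, the group $\Alt(\Omega_j)$ is contained in $\Gamma$. More precisely, there are $i\in[d]$ and $\rho\in\Alt(\Omega_j)$, depending only on $k_0,\dots,k_j$ and $c_j$, such that
\[
\Alt(\Omega_{j+1})=\langle\Alt(\Omega_j),\ a_i\rho a_i^{-1}\rangle.
\]
\end{lemma}

\begin{proof}
As $\Alt(\Omega_1)\leq\Gamma$, it suffices to prove the second statement. Choose $(p,i)\in c_j$, and consider the points $y=(p,k_j)$ and $y'=(p,1)$ of $\Omega_j$. Choose four distinct points $f,f',g,g'\in\Omega_j$ whose coordinate $0$ is at most $4$. Write $k=k_{j+1}$, and $z_n=(z,n)\in\Omega_{j+1}$ for $z\in\Omega_j$ and $n\in[k]$.

Let $\rho=(y\;f\;f')\in\Alt(\Omega_j)$. On the support of $\rho$ in $X$, the homeomorphism $a_i$ agrees with $b_{j,i}$. Consequently,
\begin{equation}\label{eq:u}
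u:=a_i\rho a_i^{-1}=(y_k\;f_k\;f'_k)\prod_{n=1}^{k-1}(y'_{n+1}\;f_n\;f'_n)\in\Alt(\Omega_{j+1}).
\end{equation}
Put $K=\langle\Alt(\Omega_j),u\rangle$ and $A_n=\Omega_j\times\{n,\dots,k\}$. We show by downward induction on $n$ that $\Alt(A_n)\leq K$. The case $n=1$ is the required statement.

The element $\sigma=(y\;g\;g')\in\Alt(\Omega_j)$ acts on $\Omega_{j+1}$ as $\prod_{n=1}^k(y_n\;g_n\;g'_n)$. Its support meets that of $u$ only in $y_k$. By (A3), $K$ contains $[u,\sigma]=(y_k\;f_k\;g_k)$. Conjugating by $\Alt(\Omega_j)$ gives all $3$-cycles in $A_k$, so $\Alt(A_k)\leq K$.

Now suppose that $n<k$ and $\Alt(A_{n+1})\leq K$. Then $K$ contains
\[
u\,(y'_{n+1}\;g_{n+1}\;g'_{n+1})\,u^{-1}=(f_n\;g_{n+1}\;g'_{n+1}).
\]
Conjugating first by $\Alt(\Omega_j)$ and then by $\Alt(A_{n+1})$, we find that $K$ contains $(z_n\;g_{n+1}\;g'_{n+1})$ for every $z\in\Omega_j$. By (A2), $\Alt(A_n)\leq K$.
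\end{proof}

\begin{prop}\label{prop:simple}
For any gluing data, $\Gamma$ is an infinite simple group which is generated by $d+1$ elements and contains a copy of every finite group.
\end{prop}

\begin{proof}
The elements $a_1$ and $m$ have disjoint supports, and $a_1^2=m^3=1$. Both are therefore powers of $a_1m$, so that $\Gamma=\langle t,a_1m,a_2,\dots,a_d\rangle$. By Lemma~\ref{lem:alt}, $\Gamma$ contains the infinite simple group
\[
L=\bigcup_{j\geq1}\Alt(\Omega_j),
\]
into which every finite group embeds. It remains to show that $\Gamma$ is simple. Let $N$ be a non-trivial normal subgroup.

\begin{claim}
$L\leq N$.
\end{claim}

\begin{proof}[Proof of claim]
This is the classical double commutator argument. Take $1\neq\gamma\in N$. By continuity, there is a cylinder $C=\{x\in X: x|_j=p\}$ with $\gamma C\cap C=\emptyset$. Choose non-commuting elements $h_1,h_2\in\Alt(\{p\}\times[k_{j+1}])\leq L$. They are supported in $C$, so they commute with $\gamma h_1\gamma^{-1}$. Hence $[[\gamma,h_1],h_2]=[h_1^{-1},h_2]$ is a non-trivial element of $N\cap L$. As $L$ is simple, the claim follows.
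\end{proof}

Let $\tau$ be a cycle of length $k_0$ on $\Omega_0$. Since $k_0$ is odd, $\tau\in L$.

\begin{claim}
For every $i\in[d]$, we have $\prod_{r=0}^{k_0-1}\tau^ra_i\tau^{-r}=1$.
\end{claim}

\begin{proof}[Proof of claim]
Fix $y=(x_1,x_2,\dots)$. There is at most one $j\geq1$ such that $x_h\in I_h$ for $1\leq h<j$ and $(x_j,x_{j+1})$ is one of the pairs defining a junction of stage $j$. If there is no such $j$, then $a_i$ fixes $\Omega_0\times\{y\}$ pointwise, and so does the product.

Otherwise, let $y^*$ be obtained from $y$ by crossing that junction, and put
\[
C=\{x_0\in\Omega_0:((x_0,x_1,\dots,x_{j-1}),i)\in c_j\}.
\]
The map $a_i$ interchanges $(x_0,y)$ and $(x_0,y^*)$ if $x_0\in C$, and fixes both otherwise. So $\tau^ra_i\tau^{-r}$ interchanges these two points if $\tau^{-r}x_0\in C$, and fixes both otherwise. The first case occurs for exactly $|C|$ values of $r$, and $|C|$ is even by (P4).
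\end{proof}

In $\Gamma/N$, the images of $t$, $m$ and $\tau$ are trivial by the first claim. By the second, the image of $a_i$ has order dividing the odd number $k_0$. As $a_i^2=1$, this image is trivial too. Hence $N=\Gamma$.
\end{proof}

\subsection{Paths and finite subgroups}

Let $F$ be the free group on the letters $t,m,a_1,\dots,a_d$, and let $\pi\colon F\to\Gamma$ be the natural map. For $j\geq1$, define $\pi_j\colon F\to\Sym(\Omega_j)$ by
\[
\pi_j(t)=t,\qquad\pi_j(m)=m,\qquad\pi_j(a_i)=\prod_{1\leq h<j}b_{h,i}.
\]
Note that $\pi_j$ depends only on $k_0,\dots,k_j$ and $c_1,\dots,c_{j-1}$.

If $w=s_\ell\cdots s_1\in F$ is a reduced word, the \emph{path} of $w$ from $x\in X$ is the sequence $x,\pi(s_1)x,\dots,\pi(w)x$. We define $\pi_j$-paths in $\Omega_j$ in the same way. A step of a path in $X$ has \emph{stage $j$} if its letter is $a_i^{\pm1}$ for some $i$ and its initial point is moved by $b_{j,i}$.

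\begin{lemma}\label{lem:paths}
For $j\geq2$, the following hold.
\begin{enumerate}
\item The coordinate $x_j$ is changed only by steps of stage $j-1$, which change it by $\pm1$, and by steps of stage $j$, which interchange the values $1$ and $k_j$. In particular, each step changes $x_j$ by at most $1$ modulo $k_j$.
\item At both ends of a step of stage $j$, we have $x_j\in\{1,k_j\}$. At both ends of a step of stage greater than $j$, we have $x_j\in I_j$.
\item If a path has no step of stage $j$, then its projection to $\Omega_j$ is the $\pi_j$-path of the same word.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $t$ and $m$ change only the coordinates $0$ and $1$, and $b_{h,i}$ changes only the coordinates $h$ and $h+1$. This gives (1), and (2) follows from (P3). For (3), observe that a step of stage greater than $j$ does not change $x|_j$. At such a step $x|_j\in P_j$, and this point is fixed by every $\pi_j(a_i)$. All remaining steps agree with $\pi_j$ by definition.
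\end{proof}

The next lemma shows that confining a single coordinate is enough to make a subgroup finite, however the later parameters are chosen. We will use it both for $d$-generated subgroups and for amenability.

\begin{lemma}\label{lem:finite}
Let $E\subseteq F$ be a finite set of words of length at most $\ell$, let $j\geq2$, and let $M$ be an integer with $M+2\ell\leq D_j$. Suppose that, on each orbit of $H=\langle\pi(E)\rangle$ in $X$, the values of $x_j$ lie in a set of at most $M$ consecutive residues modulo $k_j$. Then $H$ is finite.
\end{lemma}

\begin{proof}
Let $O$ be an orbit of $H$, and consider all paths of words in $E$ starting in $O$. Their union $\widehat O$ contains $O$ (we may assume $E\neq\emptyset$), and is connected by the steps of these paths.

By Lemma~\ref{lem:paths}(1), the values of $x_j$ on $\widehat O$ lie in a set of at most $M+2\ell\leq D_j$ consecutive residues. Such a set cannot meet both $\{1,k_j\}$ and $I_j$. By Lemma~\ref{lem:paths}(2), steps of stage $j$ and steps of stage greater than $j$ do not both occur.

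If no step of stage greater than $j$ occurs, then all coordinates beyond $j+1$ are constant on $O$. Thus $|O|\leq|\Omega_{j+1}|$.

Otherwise, let $h>j$ be the least stage greater than $j$ which occurs. No step has stage $j,\dots,h-1$, so $x_h$ is changed only by steps of stage $h$. By connectedness, $x_h\in\{1,k_h\}$ throughout $\widehat O$, and hence no step has stage greater than $h$. It follows that $\widehat O$ lies in a single junction of stage $h$, and that all coordinates other than $0,\dots,j,h,h+1$ are constant on it. Thus $|O|\leq2|\Omega_j|\leq|\Omega_{j+1}|$.

We conclude by Lemma~\ref{lem:bounded}.
\end{proof}

\section{Choosing the gluing data}\label{sec:choice}

We now choose the parameters recursively. The set $c_J$ is used to make one $d$-generated subgroup finite, and the integer $D_{J+1}$ is used to produce one almost invariant measure. In both cases, the conclusion survives all later choices. Partial choices of gluing data are always assumed to satisfy the relevant instances of (P1)--(P4).

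\subsection{Hiding a junction from $d$ elements}

\begin{prop}\label{prop:hide}
Let $J\geq3$, and suppose that $k_j$ and $D_j$ have been chosen for $j\leq J-1$, and $c_j$ for $j\leq J-2$. Let $w_1,\dots,w_d\in F$ be words of length at most $J$. Then there is a set $c_J$ satisfying \textup{(P3)} and \textup{(P4)} such that, for all gluing data extending these choices, the group $H=\langle\pi(w_1),\dots,\pi(w_d)\rangle$ is finite.
\end{prop}

Let us first describe the idea. A junction of stage $J$ involves two copies of $\Omega_{J-1}$, and $c_J$ turns them into a double cover of $\Omega_{J-1}$. We want this cover to be connected for $\Gamma$, which only requires $c_J\neq\emptyset$. We also want it to split for $H$, at least over those orbits which reach the ends of $\Omega_{J-1}$ and could continue beyond them. The latter is a system of linear equations.

\begin{proof}[Proof of Proposition~\ref{prop:hide}]
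Write $\Omega=\Omega_{J-1}$ and $P=P_{J-1}$, and let
\[
B=\{p\in\Omega: p_{J-1}\leq J\ \text{ or }\ p_{J-1}>k_{J-1}-J\}.
\]
Since $D_{J-1}\geq J$, we have $B\subseteq\Omega\setminus P$. Let $Z\subseteq\Omega$ be the union of those orbits of $\langle\pi_{J-1}(w_1),\dots,\pi_{J-1}(w_d)\rangle$ which meet $B$.

For $c\subseteq P\times[d]$, $p\in\Omega$ and $r\in[d]$, consider the $\pi_{J-1}$-path of $w_r$ from $p$. Count the steps which start at some point $q$ and have letter $a_i^{\pm1}$, where $(q,i)\in c$. Let $\chi_c(p,r)\in\F_2$ be the parity of this number. It is an $\F_2$-linear function of the indicator function of $c$.

\begin{claim}\label{claim:linear}
There are a set $c_J$ satisfying \textup{(P3)} and \textup{(P4)}, and a function $\varphi\colon Z\to\F_2$ vanishing on $B$, such that
\begin{equation}\label{eq:coboundary}
\chi_{c_J}(p,r)=\varphi(p)+\varphi(\pi_{J-1}(w_r)p)\qquad(p\in Z,\ r\in[d]).
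\end{equation}
\end{claim}

\begin{proof}[Proof of claim]
We regard the indicator function of $c_J$ and the values of $\varphi$ on $Z\setminus B$ as unknowns in $\F_2$. There are $d|P|+|Z|-|B|$ of them. Condition \eqref{eq:coboundary} consists of $d|Z|$ homogeneous linear equations, and (P4) of at most $d|\Omega|/k_0$. By \eqref{eq:density} and (P1), the number of unknowns exceeds the number of equations by at least
\begin{align*}
d|P|-(d-1)|Z|-|B|-\frac{d|\Omega|}{k_0}
&\geq|\Omega|-(d+1)|\Omega\setminus P|-\frac{d|\Omega|}{k_0}\\
&\geq\Bigl(1-\frac7{10}-\frac1{20}\Bigr)|\Omega|>0.
\end{align*}
So there is a non-zero solution. If it had $c_J=\emptyset$, then $\varphi$ would be constant on each orbit in $Z$. Each of these orbits meets $B$, so $\varphi$ would be zero as well, a contradiction. Hence $c_J\neq\emptyset$.
\end{proof}

Fix such $c_J$ and $\varphi$, and any gluing data extending our choices. We define a perturbation $\nu$ of the coordinate $x_{J+1}$. If $x$ lies in no junction of stage $J$, put $\nu(x)=x_{J+1}$. If $x$ lies in the $n$-th junction of stage $J$, write $p=x|_{J-1}$ and put
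\begin{equation}
\nu(x)=\begin{cases}
x_{J+1}&\text{if }p\in Z\text{ and }\varphi(p)=0,\\
2n+1-x_{J+1}&\text{if }p\in Z\text{ and }\varphi(p)=1,\\
n+\frac12&\text{if }p\notin Z.
\end{cases}
\end{equation}
The second line interchanges the two possible values $n$ and $n+1$ of $x_{J+1}$. In all cases, $|\nu(x)-x_{J+1}|\leq1$.

\begin{claim}\label{claim:nu}
Let $x\in X$, $r\in[d]$ and $x'=\pi(w_r)x$. Then either $\nu(x')=\nu(x)$, or both $\nu(x)$ and $\nu(x')$ belong to $\{1,k_{J+1}\}$.
\end{claim}

\begin{proof}[Proof of claim]
Consider the path of $w_r$ from $x$, which has at most $J$ steps. Write $p=x|_{J-1}$ and $p'=x'|_{J-1}$. We use Lemma~\ref{lem:paths} throughout.

Suppose first that the path has a step of stage $J+1$. At this step, coordinate $J$ lies in $I_J$. As $D_J\geq J$, that coordinate avoids $\{1,k_J\}$ along the whole path. So no point of the path lies in a junction of stage $J$, and no step has stage $J$. Coordinate $J+1$ is then changed only by steps of stage $J+1$, and lies in $\{1,k_{J+1}\}$ along the whole path. Since $\nu$ agrees with this coordinate at $x$ and $x'$, the second alternative holds.

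Suppose next that the path has a step of stage $J-1$. At this step, coordinate $J-1$ lies in $\{1,k_{J-1}\}$, so every point of the path projects into $B$. In particular, coordinate $J-1$ avoids $I_{J-1}$, and no step has stage $J$ or greater. Thus $x'_{J+1}=x_{J+1}$. As $p,p'\in B\subseteq Z$ and $\varphi$ vanishes on $B$, we get $\nu(x')=x'_{J+1}=x_{J+1}=\nu(x)$.

Finally, suppose that no step has stage $J-1$ or $J+1$. Then the path projects to the $\pi_{J-1}$-path of $w_r$ from $p$, and the coordinates $J$ and $J+1$ are changed only by steps of stage $J$. If $x$ lies in no junction of stage $J$, these coordinates are constant, and $\nu(x')=\nu(x)$. If $x$ lies in the $n$-th junction of stage $J$, then so does the entire path, and the number of crossings has parity $\chi_{c_J}(p,r)$. If $p\notin Z$, then $p'\notin Z$ and $\nu(x')=n+\frac12=\nu(x)$. If $p\in Z$, then $p'\in Z$, and \eqref{eq:coboundary} says that $x'_{J+1}\neq x_{J+1}$ precisely when $\varphi(p')\neq\varphi(p)$. Again $\nu(x')=\nu(x)$.
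\end{proof}

By Claim~\ref{claim:nu}, on each orbit of $H$ the function $\nu$ either is constant or takes its values in $\{1,k_{J+1}\}$. In the first case, $x_{J+1}$ lies among three consecutive integers. In the second, it lies in $\{k_{J+1}-1,k_{J+1},1,2\}$. Since $D_{J+1}\geq2J+4$, Lemma~\ref{lem:finite} applies with $j=J+1$, $\ell=J$ and $M=4$. Hence $H$ is finite.
\end{proof}

\subsection{Arranging amenability}

\begin{prop}\label{prop:amenable}
Let $J\geq1$, and suppose that $k_j$, $D_j$ and $c_j$ have been chosen for $j\leq J$. There is an integer $D$ such that, for all gluing data extending these choices with $D_{J+1}\geq D$, there is a probability measure $\eta$ on $\Gamma$ satisfying
\[
\|s\eta-\eta\|_1\leq1/J\qquad(s\in\{t,m,a_1,\dots,a_d\}).
\]
\end{prop}

\begin{proof}
We compare $\Omega_{J+1}$ with a bi-infinite row of copies of $\Omega_J$. Define an action $\lambda$ of $F$ on $\Omega_J\times\Z$ as follows. The letters $t$ and $m$ act on the first factor. The letter $a_i$ acts by $\pi_J(a_i)$ on the first factor and, in addition, interchanges $(p,k_J,n)$ with $(p,1,n+1)$ for all $(p,i)\in c_J$ and $n\in\Z$.

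This action depends only on the choices already made. It commutes with the translations of $\Z$, so $\lambda(F)$ is a subgroup of $\Z^{\Omega_J}\rtimes\Sym(\Omega_J)$ and is therefore amenable. Let $E\subseteq\ker\lambda$ be the finite set given by Lemma~\ref{lem:reiter} for $\varepsilon=1/J$. Let $\ell\geq1$ bound the lengths of the words in $E$, and put $D=4\ell$.

Consider any extension of the data with $D_{J+1}\geq D$, and let
\[
X^\circ=\{x\in X:\ell<x_{J+1}\leq k_{J+1}-\ell\}.
\]
Take $x\in X^\circ$ and $e\in E\cup E^{-1}$. Every step of the path of $e$ from $x$ starts at a point whose coordinate $J+1$ lies in $\{2,\dots,k_{J+1}-1\}$. In particular, no step has stage $J+1$, so the path projects to a $\pi_{J+1}$-path in $\Omega_{J+1}\subseteq\Omega_J\times\Z$. On $\Omega_J\times\{2,\dots,k_{J+1}-1\}$, each letter acts in the same way under $\pi_{J+1}$ and under $\lambda$. As $\lambda(e)=1$, we conclude that $(\pi(e)x)|_{J+1}=x|_{J+1}$.

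Thus $X^\circ$ is invariant under $\langle\pi(E)\rangle$, and $x_{J+1}$ is constant on each orbit in $X^\circ$. The complement of $X^\circ$ is then invariant too, and there $x_{J+1}$ lies among $2\ell$ consecutive residues modulo $k_{J+1}$. By Lemma~\ref{lem:finite} with $j=J+1$ and $M=2\ell$, the group $\langle\pi(E)\rangle$ is finite. Lemma~\ref{lem:reiter} now provides $\eta$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a sequence $(\mathbf w_J)_{J\geq3}$ of $d$-tuples in $F$ in which every $d$-tuple occurs, and such that the words in $\mathbf w_J$ have length at most $J$. This is possible because we may insert trivial tuples into any enumeration.

Choose $k_0$, $D_1$ and $k_1$ subject to (P1) and (P2). For $J=1,2,\dots$, suppose that $k_j$ and $D_j$ are defined for $j\leq J$, and $c_j$ for $j<J$. We continue as follows.
\begin{enumerate}
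\item If $J\leq2$, let $c_J$ be any set satisfying (P3) and (P4). For instance, take $\{(p,1),(p',1)\}$, where $p,p'\in P_{J-1}$ differ exactly in coordinate $0$. If $J\geq3$, let $c_J$ be given by Proposition~\ref{prop:hide} for $\mathbf w_J$.
\item Choose $D_{J+1}\geq2J+4$ at least as large as the integer given by Proposition~\ref{prop:amenable}.
\item Choose any $k_{J+1}\geq2^{J+3}(d+1)D_{J+1}$.
\end{enumerate}
This produces gluing data. The associated group $\Gamma$ is infinite and satisfies (i), (iii) and (v) by Proposition~\ref{prop:simple}. Every $d$-tuple in $\Gamma$ is the image of some $\mathbf w_J$, so (ii) holds by Proposition~\ref{prop:hide}. By Proposition~\ref{prop:amenable}, $\Gamma$ satisfies Reiter's condition, which gives (iv).

It remains to count the groups. Make the choices in (1) and (2) by a fixed rule, and allow two values at each occurrence of (3). This gives $2^{\aleph_0}$ sets of gluing data.

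By induction on $J$, there is a finite set $W_{J+1}\subseteq F$, depending only on the choices made before $k_{J+1}$, such that $\pi(W_{J+1})$ generates $\Alt(\Omega_{J+1})$ and consists of permutations which do not depend on the choices made after $k_{J+1}$. Indeed, start with $W_1=\{t,m\}$. Given $W_J$, write the element $\rho$ of Lemma~\ref{lem:alt} as $\pi(v)$ with $v\in\langle W_J\rangle$, and put $W_{J+1}=W_J\cup\{a_iva_i^{-1}\}$. The image of the new word is given by \eqref{eq:u}.

If two sets of data first differ at $k_{J+1}$, then the images of $W_{J+1}$ generate finite groups of different orders, so the two maps $\pi$ have different kernels. A countable group admits only countably many homomorphisms from $F$. Hence we obtain $2^{\aleph_0}$ isomorphism classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), take $d=2$ in Theorem~\ref{thm:main}. The group is infinite and finitely generated, so it is not locally finite. Binary finiteness passes to subgroups and quotients, and therefore implies biprimitive finiteness. Elements of every finite order exist by (v).

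For (2), take $d=n-1$. The group is a torsion group by (ii). It is generated by $n$ elements, while any $n-1$ elements generate a finite, and hence proper, subgroup.
\end{proof}

\end{document}
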